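\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{On finite-time blow-up of smooth bi-rotational Euler flows\\ in $\R^4$ and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth decaying Euler flows in $\R^4$ with bi-rotational symmetry are global when they have no swirl, by a theorem of Choi, Jeong and Lim. We prove that this fails as soon as one swirl is allowed. For every $d\ge4$ we construct a smooth, compactly supported, $SO(2)\times O(d-2)$-symmetric datum in $\R^d$ whose unforced Euler evolution blows up in finite time. The singular set is one orbit of the symmetry group, and the $L^p$ norms of the velocity gradient stay below a fixed power of $p$. The proof is a cascade of short waves, each tuned so that its shear rate has an almost double zero in time.
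\end{abstract}

\section{Introduction}

This paper concerns the incompressible Euler equations
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0
\end{equation}
in $\R^d$, $d\ge4$. Choi, Jeong and Lim \cite{CJL} proposed bi-rotational symmetry in $\R^4$ as a new geometry in which to test regularity against singularity formation. They derived the reduced system and proved global regularity for its swirl-free part. We show that the full system has singular solutions with smooth data.

\subsection{The bi-rotational system}

Write $x=(x',x'')\in\R^2\times\R^{d-2}$, $r=|x'|$ and $s=|x''|$. Let $e^r,e^s$ be the two radial unit vectors, and let $e^\theta$ be the angular unit vector of the first plane. We consider velocities
\begin{equation}\label{ansatz}
u=\bar u+u^\theta e^\theta,\qquad \bar u=u^re^r+u^se^s,
\end{equation}
whose coefficients depend only on $(t,r,s)$. For $d=4$ this is the class of \cite{CJL} with the second swirl equal to zero. Under \eqref{ansatz}, the Euler equations become
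\begin{equation}\label{reduced}
(\partial_t+\bar u\cdot\nabla)\bar u+\nabla p=\frac{(ru^\theta)^2}{r^3}e^r,\qquad
(\partial_t+\bar u\cdot\nabla)(ru^\theta)=0,\qquad \dv\bar u=0 .
\end{equation}

\subsection{Main results}

We use two classical facts \cite{Kato,BKM,KP}. First, \eqref{euler} is locally well posed in $H^m$ for $m>d/2+1$, with continuous dependence on the data on compact subintervals of the lifespan. Second, the lifespan $T_*$ does not depend on $m$, and if it is finite then $\int_0^{T_*}\|\nabla\times u\|_{L^\infty}dt=\infty$.

\begin{thm}\label{main}
For every $d\ge4$ there is a datum $u_0=u_0^\theta(r,s)e^\theta\in C_c^\infty(\R^d)$ for which the smooth solution of \eqref{euler} has a finite lifespan $T_*$. In particular,
\[
\int_0^{T_*}\|\nabla\times u(t)\|_{L^\infty}\,dt=\infty .
\]
\end{thm}

The singularity is localized and very weak.

\begin{thm}\label{structure}
The solution in Theorem \ref{main} can be chosen bounded on $[0,T_*)\times\R^d$ and with the following properties.
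\begin{enumerate}
\item There is an orbit $\mathcal S=\{r=r_*,\,s=s_*\}$, with $r_*s_*>0$, such that every spatial derivative of $u$ is bounded up to time $T_*$ outside any neighborhood of $\mathcal S$. The gradient $\nabla u$ is unbounded near every point of $\mathcal S$.
\item There is $C$ such that $\|\nabla u(t)\|_{L^p}\le Cp^C$ for all $t<T_*$ and $2\le p<\infty$.
\end{enumerate}
\end{thm}

\begin{rmk}
Since $\varepsilon u(\varepsilon t,x)$ also solves \eqref{euler}, the datum can be made arbitrarily small in any $H^m$. Thus the swirl-free assumption in \cite[Theorem 1.2]{CJL} cannot be replaced by smallness of the swirl, or even of the whole datum.
\end{rmk}

\begin{rmk}
The result has clear limits. The singular orbit is away from the axes, the datum is finely tuned, and we prove no stability. The argument does not apply with viscosity. We do not decide whether smooth bi-rotational flows can become singular on an axis or at the origin.
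\end{rmk}

\subsection{Key ideas}

\textbf{The cascade.} We build exact solutions on decreasing time intervals. Each is obtained from the previous one by adding a localized short wave around one marked particle. The wave steepens the gradient of $ru^\theta$, and the steeper gradient amplifies the next wave by centrifugal instability. To turn an approximate solution into an exact one, we prescribe initial rest and final particle positions. If the pressure Hessian is bounded from above, this boundary value problem is coercive, and its estimates are polynomial however unstable the flow is. This strategy comes from earlier work, described in Section \ref{lit}.

\medskip\noindent
\textbf{The double return.} A wave that steepens the gradient also creates shear. The shear turns the next wave away from the unstable direction, so strong amplification occurs only near a time at which the shear rate returns to zero. In \cite{BCH} this zero is simple. The amplification exponents then grow geometrically, and consecutive frequencies are powers of one another. The mean flow generated by each wave is therefore not negligible in high norms, and it needs a separate analysis.

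Our new step is to make the shear rate and its time derivative almost vanish together. This configuration reproduces itself. In a rescaled time $z\in[0,1]$, the amplitude of the next wave solves, to leading order,
\[
(Q^2\sigma_z)_z=(\lambda-QQ'')\sigma,\qquad Q(z)=\tfrac12z^2-\tfrac16z^3 .
\]
The parameter $\lambda$ is set by the size of the current wave. At the second zero of $\lambda-QQ''$, the flux $Q^2\sigma_z$ is negative for small $\lambda$ and positive for larger $\lambda$. An intermediate value gives the next double return.

The amplification exponent is now a positive \emph{power} of the gradient. If the gradients at stage $j$ have size $P_j$, we can use the frequency $K_j=\exp(P_j^{1/30})$. This exceeds every power of $K_{j-1}$, so all mean flows are small in high norms and an ordinary WKB expansion suffices. The same gap between frequency and gradient gives the $L^p$ bound in Theorem \ref{structure}.

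\subsection{Literature review}\label{lit}

\subsubsection{Symmetric flows in higher dimensions}
Drivas and Elgindi \cite{DE} drew attention to singularity formation in high dimensions. Khesin and Yang \cite{KY} found collapsing products of spheres for the related skew-mean-curvature flow. For swirl-free bi-rotational flows, Jeong and Lim \cite{JL} proved growth of the support, and Egamberganov and Lim \cite{EL} extended global regularity to $d\le6$. Singular solutions of limited regularity in higher dimensions are constructed in \cite{SWZZ,HD}. We know of no earlier bi-rotational singularity arising from smooth data.

\subsubsection{Singularities in three dimensions}
Elgindi \cite{El} proved blow-up for $C^{1,\alpha}$ data, and Elgindi and Pasqualotto \cite{EP} used centrifugal instability in that class. Chen and Hou \cite{CH} treated smooth data in the presence of a boundary. Cascades of waves were introduced for forced flows by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Unforced blow-up from smooth data was obtained in 2026 \cite{OAI,Zh,ABC}, by means of endpoint problems with a one-sided bound on the pressure Hessian. That such a bound makes the action convex on short intervals goes back to Brenier \cite{Br}.

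The closest work is that of Bang, Cheskidov and Hou \cite{BCH}, who construct an interior singularity for smooth axisymmetric flows between two cylinders. They report a related result in $\R^3$ by Shao, Wei and Zhang; see also \cite{AX}. We take several devices from \cite{BCH}:
\begin{itemize}
\item the conditions of initial rest and terminal position;
\item one-sided wave profiles;
\item the comparison argument in Lemmas \ref{ray} and \ref{growth};
\item the use of a time at which the shear rate vanishes.
\end{itemize}
Several of these are credited there to work of X.~Chen, H.~Hou and H.~Xiang on the Boussinesq equations. The underlying plane waves are classical \cite{CC}. Our proof does not rely on the results of these papers.

\subsection{Outline of the paper}

Section \ref{prelim} sets up the Lagrangian equations and the amplitude equation. Section \ref{exact} finds exact flows near approximate ones, and Section \ref{insert} inserts one wave. Section \ref{return} proves that the double return reproduces itself. Section \ref{final} iterates the construction.

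\section{Preliminaries}\label{prelim}

The words \emph{invariant} and \emph{equivariant} refer to the group $O(2)\times O(d-2)$. We write $\PP$ for the Leray projection, $\PP^\perp=I-\PP$, and $(a\otimes b)c=a(b\cdot c)$. For a matrix, $H\le\kappa$ means that its symmetric part is at most $\kappa I$. Constants $C,c>0$ depend only on $d$ and on the functions $\Gamma,U$ fixed below. Further dependence is shown by subscripts.

\subsection{The Lagrangian formulation}

Fix a point $y_*$ with $r=s=2$.

\begin{lem}\label{Gamma}
There is an invariant $\Gamma\in C_c^\infty(\{1<r,s<3\})$ such that $\varrho=\Gamma^2$ and $b=\PP(\varrho r^{-3}e^r)$ satisfy $\partial_s\varrho(y_*)\neq0$ and $\partial_sb^r(y_*)\ne0$.
\end{lem}

\begin{proof}
Take invariant cutoffs $\Gamma_0,\chi$ with $\chi(y_*)=1$ and $\Gamma_0=1$ near the support of $\chi$. Put $\varrho=\Gamma_0^2\pm\varepsilon\chi\sin((s-2)/\varepsilon)$. For small $\varepsilon$ this is the square of a smooth function, and $\partial_s\varrho(y_*)=\pm1$. The divergence of $(\varrho-\Gamma_0^2)r^{-3}e^r$ is $O(\varepsilon^{1/2})$ in $C^{1/2}$. By the Schauder estimate, $\partial_sb^r(y_*)=b_0\pm\frac18+O(\varepsilon^{1/2})$, where $b_0$ depends only on $\Gamma_0$. One of the two signs works.
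\end{proof}

Fix this $\Gamma$, and an invariant $U\in C_c^\infty(\R^d)$ equal to $1/(2r^2)$ on $\{\frac12\le r\le4,\ s\le4\}$. For $T\le1$ let $\cX^m$ be the space of vector fields in $C^2([-T,T];H^m)$ that are \emph{even in time}, with norm $\|\cdot\|_m$. Let $\cY^m$ be the space of even pairs in $C^0([-T,T];\PP H^m)\times C^2([-T,T];\PP^\perp H^m)$. For $X=\id+Z$ with $Z\in\cX^m$, put $F=\nabla X$ and
\begin{align}
\cE(X)&=\Big(\PP\big(F^T\ddot X-U(X)\nabla\varrho\big),\ \nabla\Delta^{-1}(\det F-1)\Big),\label{defE}\\
H&=-\big(\ddot F+\nabla U(X)\otimes\nabla\varrho\big)F^{-1}.\label{defH}
\end{align}

For $m\ge d$, the map $\cE:\id+\cX^m\to\cY^m$ is smooth, and each of its derivatives is bounded by a polynomial in $\|Z\|_m$. No derivative is lost in the first component, because the curl of $F^T\ddot X$ involves only the products $\partial_iX\cdot\partial_j\ddot X$, which lie in $H^{m-1}$. In the second component, $\det F-1-\dv Z$ lies in $L^1\cap H^{m-1}$, and $\nabla\Delta^{-1}$ maps this space into $H^m$ because $d\ge3$.

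\begin{defn}
A \emph{flow} on $[0,T]$ is an equivariant map $X=\id+Z$ with $Z\in\bigcap_m\cX^m$, $|Z|+|\dot Z|\le\frac14$ and $\cE(X)=0$.
\end{defn}

For a flow, $X(t)$ is proper and has Jacobian one, so it is a diffeomorphism. Moreover $\ddot X+\varrho\nabla U(X)+\nabla p(X)=0$ for some $p$. Hence
\begin{equation}\label{eulerian}
u=\dot X\circ X^{-1}+r^{-1}(\Gamma\circ X^{-1})e^\theta
\end{equation}
is a smooth solution of \eqref{reduced}, and so of \eqref{euler}. Since $\dot X(0)=0$, its datum is a compactly supported pure swirl. We do not require $X(0)=\id$. Differentiating the equation gives $H=\nabla^2p(X)+\varrho\nabla^2U(X)$, so $H$ is symmetric.

Let $X_0$ be the flow map of $\bar u$ for the local solution with datum $r^{-1}\Gamma e^\theta$. It is even in time by reversibility, and $\ddot X_0(0)=b$. Fix $\kappa\ge1$ such that its matrix $H$ satisfies $H\le\kappa-1$ for short times. \emph{From now on all time intervals satisfy $\kappa T^2\le1$.} A flow is called \emph{admissible} if $H\le\kappa$ everywhere.

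\subsection{The amplitude equation}

Let $X$ be an admissible flow and let $y$ be a label in $\{1<r,s<3\}$. By equivariance, $F$ and $H$ preserve the plane spanned by $e^r,e^s$. We identify vectors in this plane with their two components. The determinant of the $2\times2$ block of $F$ lies in $[c,C]$, because $F$ acts on the remaining directions by ratios of radii. Write $R$ for the $r$-coordinate of $X$.

For a nonzero vector $e$ in this plane, put $w=Fe$. By \eqref{defH},
\begin{equation}\label{jacobi}
\ddot w+Hw=(e\cdot\nabla\varrho)R^{-3}e^r .
\end{equation}
Therefore the condition $w\cdot(\partial_t^2+H)(\zeta w)=0$ is the \emph{amplitude equation}
\begin{equation}\label{amp}
\partial_t(|w|^2\dot\zeta)=\gamma\zeta,\qquad \gamma=-(e\cdot\nabla\varrho)\,w^r/R^3 .
\end{equation}
It does not change when $e$ is multiplied by a nonzero constant.

\begin{lem}\label{ray}
\begin{enumerate}
\item The even solution of \eqref{amp} with $\zeta(0)=1$ is positive and satisfies $\partial_t\log(|w|\zeta)\ge-2\sqrt\kappa$ on $[0,T]$.
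\item Let $\zeta$ solve \eqref{amp}, let $\xi\ne0$ lie in the same plane with $\xi\cdot e=0$, and put $\nu=F^{-T}\xi$. For a constant $a$, the matrix $F+a\zeta w\otimes\xi$ has determinant one. Substituting it for $F$ in \eqref{defH} gives $H+ah\,\nu\otimes\nu/|\nu|^2$, where
\begin{equation}\label{defh}
h=-2\dot\zeta\,\nu\cdot\dot w-\zeta(e\cdot\nabla\varrho)\,\nu^r/R^3 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=|w|\zeta$ and $\hat w=w/|w|$. Then $\ddot D=(|\partial_t\hat w|^2-\hat w\cdot H\hat w)D$ and $\dot D(0)=0$. So $\ddot D\ge-\kappa D$ as long as $D>0$, and $D/\cos(\sqrt\kappa t)$ is nondecreasing. Since $\sqrt\kappa T\le1$ and $\tan1<2$, this proves (1).

The vector $(\partial_t^2+H)(\zeta w)$ is orthogonal to $w$, and hence parallel to $\nu$. By \eqref{jacobi} it equals $-h\nu/|\nu|^2$. Since $\nu\cdot w=0$, the matrix $F_a=F+a\zeta w\otimes\xi$ has determinant one and satisfies $F_a^T\nu=\xi$. Now (2) follows from
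\[
\ddot F_a+HF_a+\nabla U(X)\otimes\nabla\varrho=-ah|\nu|^{-2}\,\nu\otimes\xi .\qedhere
\]
\end{proof}

We attach a distinguished wave to every admissible flow on $[0,T]$. At the label $y_*$, put
\begin{equation}\label{dist}
\begin{gathered}
e=F(T)^{-1}e^s,\qquad \ell=F(T)^{-1}e^r,\qquad \xi=F(T)^Te^r,\qquad g=\nabla\varrho(y_*),\\
w=Fe,\qquad v=F\ell,\qquad \nu=F^{-T}\xi .
\end{gathered}
\end{equation}
Thus $\xi\cdot e=0$, $\xi\cdot\ell=1$, $w(T)=e^s$ and $v(T)=\nu(T)=e^r$. Let $\sigma$ be the even solution of \eqref{amp} with $\sigma(T)=1$, and let $h(t)$ be given by \eqref{defh} with $\zeta=\sigma$.

\begin{lem}\label{growth}
Suppose that $|F|,|\dot F|,|\ddot F|\le P$ at $y_*$, where $P\ge2$. For $0\le t'\le t\le T$,
\[
\sigma(t')\le P^C\sigma(t),\qquad |\dot\sigma|+|\ddot\sigma|+|h|\le P^C\sigma .
\]
The solution operator of \eqref{amp} from time $t'$ to time $t$, acting on $(\zeta,|w|^2\dot\zeta)$, has norm at most $P^C\sigma(t)/\sigma(t')$.
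\end{lem}

\begin{proof}
The vectors in \eqref{dist} are bounded by $P^C$, and $|w|\ge P^{-C}$. Lemma \ref{ray}(1) gives the first bound. The second follows from the identity $|w|^2\dot\sigma=\int_0^t\gamma\sigma$, together with \eqref{amp} and \eqref{defh}. For the last assertion, apply these bounds to the two solutions
\[
\frac{\sigma(t)}{\sigma(t')},\qquad \sigma(t')\sigma(t)\int_{t'}^t\frac{dt''}{|w|^2\sigma^2}.
\]
Their data at $t'$ are $(1,O(P^C))$ and $(0,1)$.
\end{proof}

\section{Exact flows near approximate flows}\label{exact}

In this section $X=\id+Z$ need not be a flow. We assume that
\begin{equation}\label{hyp}
m\ge d,\qquad B\ge2,\qquad \|Z\|_{m+2}\le B,\qquad \det F\ge\tfrac12,\qquad H\le\kappa .
\end{equation}
Modulo gradients, $(\nabla\eta)^T\ddot X$ equals $-\ddot F^T\eta$. Also $\dv((\det F)F^{-1}\eta)$ is the variation of $\det F$. Hence
\begin{equation}\label{DE}
D\cE(X)\eta=\big(\PP F^T(\ddot\eta+H^T\eta),\ \PP^\perp((\det F)F^{-1}\eta)\big).
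\end{equation}

\begin{lem}\label{linear}
Under \eqref{hyp}, the operator
\[
\cL\eta=\big(\PP F^T(\ddot\eta+H^T\eta),\ \PP^\perp F^{-1}\eta,\ \PP F^{-1}\eta(T)\big)
\]
is an isomorphism from $\cX^m$ to $\cY^m\times\PP H^m$, and $\|\cL^{-1}\|\le B^{C_m}$. If $X$ is equivariant, then $\cL^{-1}$ preserves equivariance.
\end{lem}

\begin{proof}
Write $\eta=FW$ and subtract from $W$ the last two components of the right side. It remains to find a divergence-free $W$ with $W(\pm T)=0$ and
\begin{equation}\label{Weq}
\PP\big(F^TF\ddot W+2F^T\dot F\dot W+F^T(\ddot F+H^TF)W\big)=f .
\end{equation}
Testing against $-W$ gives the quadratic form
\[
\iint\big(|\dot\eta|^2-\eta\cdot H\eta\big)\ \ge\ \Big(1-\frac{4\kappa T^2}{\pi^2}\Big)\iint|\dot\eta|^2\ \ge\ B^{-C}\iint\big(|\dot W|^2+|W|^2\big),
\]
by Poincar\'e's inequality on $[-T,T]$. The Lax--Milgram theorem gives a unique weak solution. By uniqueness it is even in time, and it is equivariant if $X$ and $f$ are.

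The operator $\PP F^TF$ on $\PP L^2$ is $C^1$ in time and bounded below by $B^{-C}$. So \eqref{Weq} can be solved for $\ddot W$. This bounds $\ddot W$ in $L^2_tL^2$. Since $\dot W(0)=W(T)=0$, it then bounds $W$ and $\dot W$ in $C^0_tL^2$, and finally $\ddot W$ in $C^0_tL^2$. Thus $\|W\|_0\le B^C\sup_t\|f\|_{L^2}$.

Spatial difference quotients commute with $\PP$ and preserve the conditions at $\pm T$. For $1\le|\beta|\le m$, the commutators of $\partial^\beta$ with the coefficients in \eqref{Weq} are bounded in $L^2$ by $B^{C_m}\|W\|_{|\beta|-1}$. Induction on $|\beta|$ finishes the proof.
\end{proof}

\begin{prop}\label{newton}
For each $m\ge d$ there is $n_m\ge1$ with the following property. Let $X$ be equivariant and satisfy \eqref{hyp}, with $Z\in\bigcap_{m'}\cX^{m'}$. Suppose that $\varepsilon:=\|\cE(X)\|_{\cY^{m+1}}\le B^{-3n_m}$. Then there is an equivariant $\eta$ such that $\cE(X+\eta)=0$ and
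\[
\|\eta\|_m\le B^{n_m}\varepsilon,\qquad \|\eta\|_{m'}\le(B+\|Z\|_{m'+2})^{C_{m,m'}}\quad(m'\ge m).
\]
The map $Z\mapsto\eta$ is continuous from $\cX^{m+2}$ to $\cX^m$.
\end{prop}

\begin{proof}
Put $\mathcal G(\eta)=(\cE(X+\eta),\PP F^{-1}\eta(T))$. The norm of $\det F-1$ in $C^2_tH^m$ is at most $C_m\varepsilon$. So by \eqref{DE},
\[
\|D\mathcal G(\eta)-\cL\|\le B^{C_m}(\varepsilon+\|\eta\|_m)\qquad\text{for }\|\eta\|_m\le1 .
\]
For large $n_m$, the map $\eta\mapsto\eta-\cL^{-1}\mathcal G(\eta)$ is therefore a contraction on the ball of radius $B^{-2n_m}$. Its fixed point is equivariant, depends continuously on $Z$, and satisfies the first bound. At the fixed point, $\|D\mathcal G^{-1}\|\le B^{C_m}$.

For $y_0\in\R^d$, the translate $\eta(\cdot+y_0)$ solves the same problem with $Z$, $\varrho$ and $U$ translated by $y_0$. These data depend smoothly on $y_0$. By the implicit function theorem, so does $\eta(\cdot+y_0)\in\cX^m$. Differentiate the equation $m'-m$ times in $y_0$ and invert $D\mathcal G$ at each order. This gives the second bound.
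\end{proof}

\section{Insertion of a wave}\label{insert}

Put $\cT_B=\{|r-2|+|s-2|\le1/B\}$. In the next statement, $\sigma,w,\xi,h$ belong to the distinguished wave \eqref{dist}. At labels in $\cT_B$, the components of $w$ and $\xi$ are taken in the local frame $e^r,e^s$.

\begin{prop}\label{wave}
For each integer $k\ge d$ there is $N_k$, nondecreasing in $k$, with the following property. Let $X$ be a flow on $[0,T]$ with $|Z|+|\dot Z|\le\frac18$ and $H\le\kappa'$. Let
\[
B\ge N_k,\qquad \|Z\|_{N_k}\le B,\qquad K=B^{N_k}.
\]
Let $I\subset[-B,B]$ be an interval such that
\[
\kappa'':=\kappa'+\sup_{A\in I,\ t\le T}\max\{Ah(t),0\}+B^{-1}\le\kappa .
\]
Then for each $A\in I$ there is a flow $X_+=\id+Z_+$ on $[0,T]$, continuous in $A$ with values in $\id+\cX^k$, which has these properties.
\begin{enumerate}
\item[(a)] $H_+\le\kappa''$. There is a function $a(y)$, supported in $\cT_B$, with $|a|\le|A|$ and $a(y_*)=A$, such that
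\[
\sum_{i\le2}\Big(|\partial_t^i(X_+-X)|+|\partial_t^i(F_+-F-a\,\sigma w\otimes\xi)|\Big)\le B^{-1}.
\]
\item[(b)] $\sum_{i\le2}\|\partial_t^i(X_+-X)(t)\|_{H^k}\le B^{-1}+K^k\sigma(t)$. Outside $\cT_B$, the difference $X_+-X$ agrees with a field of $\cX^k$ norm at most $B^{-1}$.
\item[(c)] $\|Z_+\|_m\le K^{C_{k,m}}$ for every $m$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. The leading term.} Let $\delta=B^{-n_0}$, where $n_0$ is a large constant independent of $k$. Choose an invariant cutoff $0\le\chi\le1$, supported in $\cT_{1/\delta}$, with $\chi(y_*)=1$. Choose an odd $2\pi$-periodic function $f$ with
\[
f'(0)=1,\qquad -\delta\le f'\le1 .
\]
For example, take $f'(\vartheta)=(\phi(\vartheta/\delta)-c_0\delta)/(1-c_0\delta)$ on $[-\pi,\pi]$. Here $\phi$ is an even bump function on $[-1,1]$ with $0\le\phi\le\phi(0)=1$, and $c_0=\frac1{2\pi}\int\phi$. Each derivative of $\chi$ and $f$ is bounded by a power of $B$. Let $\varphi=\xi^r(r-2)+\xi^s(s-2)$, so that $\nabla\varphi=\xi$.

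For $y\in\cT_{1/\delta}$, consider \eqref{amp} with the fixed vector $e$ and $w(t,y)=F(t,y)e$. Its coefficients differ from those at $y_*$ by at most $B^C\delta$. Use Lemma \ref{growth} and Gr\"onwall's inequality with the weight $\sigma$. If $n_0$ is large, the solution operator at $y$ is again bounded by $B^C\sigma(t)/\sigma(t')$. By Duhamel's formula, each derivative in $y$ costs a power of $B$.

Let $\zeta(t,y)$ be the even solution with $\zeta(0,y)=\sigma(0)$. The leading term of the wave is
\[
\eta_1^*=A\chi(y)\,\zeta(t,y)\,w(t,y)\,f(\vartheta).
\]
The function $\zeta w$, its first two time derivatives, and the corresponding function \eqref{defh} differ from their values at $y_*$ by at most $B^C\delta$.

\medskip\noindent
\textbf{Step 2. The correctors.} We seek equivariant profiles $\eta=\sum_{n\ge1}K^{-n}\eta_n$ and invariant profiles $\pi=\sum_{n\ge1}K^{-n}\pi_n$. They depend on $(t,y,\vartheta)$ and will be evaluated at $\vartheta=K\varphi(y)$. A bar denotes the mean in $\vartheta$, and a star denotes the oscillating part. Put $\tilde\nabla\eta=\nabla\eta+K\partial_\vartheta\eta\otimes\xi$ and $\tilde\nabla\pi=\nabla\pi+K\xi\,\partial_\vartheta\pi$. As in \eqref{DE}, the equation $\cE(X+\eta)=0$ follows from
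\begin{align}
F^T(\ddot\eta+H\eta)+(\tilde\nabla\eta)^T\ddot\eta-\big[U(X+\eta)-U(X)-\eta\cdot\nabla U(X)\big]\nabla\varrho+\tilde\nabla\pi&=0,\label{M}\\
\det(F+\tilde\nabla\eta)&=1 .\label{V}
\end{align}
Take $\pi_1^*=0$. Then both equations hold at order $K^0$, by Lemma \ref{ray}(2).

Write $W_n=F^{-1}\eta_n$. Since $\xi\cdot W_1^*=0$, the inverse of $F+\partial_\vartheta\eta_1\otimes\xi$ is $(I-\partial_\vartheta W_1\otimes\xi)F^{-1}$. At order $K^{-n}$ the equations therefore read
\begin{align}
F^T(\ddot\eta_n+H\eta_n)+\nabla\pi_n+\xi\Big(\partial_\vartheta\pi_{n+1}+\sum_{i+j=n+1}\partial_\vartheta\eta_i\cdot\ddot\eta_j\Big)&=S_n,\label{Mn}\\
\xi\cdot\partial_\vartheta W_{n+1}+\dv W_n-\xi\cdot F^{-1}(\nabla\eta_n)\,\partial_\vartheta W_1&=S_n'.\label{Vn}
\end{align}
Here $S_1=0$ and $S_1'=0$. The source $S_n$ is a polynomial in $\eta_1,\dots,\eta_{n-1}$ and their derivatives, with at most two time derivatives on each factor. The source $S_n'$ is a polynomial in $\nabla\eta_1,\dots,\nabla\eta_{n-1}$ and $\partial_\vartheta\eta_1,\dots,\partial_\vartheta\eta_n$. Both are at least quadratic.

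Suppose that $\eta_1,\dots,\eta_{n-1}$, $\pi_n^*$ and $\xi\cdot W_n^*$ are known. We proceed in three steps.
\begin{enumerate}
\item[(i)] Write $W_n^*=\zeta_ne+(\xi\cdot W_n^*)\ell$. The scalar product of $e$ with the oscillating part of \eqref{Mn} is equation \eqref{amp} for $\zeta_n$, with a known source. For $n\ge2$ we solve it with zero Cauchy data at $t=0$. For $n=1$ we use Step 1.
\item[(ii)] In the means of \eqref{Mn} and \eqref{Vn}, the products of $\bar\eta_n$ with $\partial_\vartheta\eta_1$ drop out. These means prescribe $\PP F^T(\partial_t^2+H)\bar\eta_n$ and $\dv\bar W_n$. The prescribed divergence is at least quadratic, so it lies in $L^1$ and $\nabla\Delta^{-1}$ can be applied. We solve for $\bar\eta_n$ by Lemma \ref{linear}, with $\PP\bar W_n(T)=0$. This also determines $\nabla\bar\pi_n$.
\item[(iii)] The scalar product of $\ell$ with the oscillating part of \eqref{Mn} determines $\pi_{n+1}^*$. The oscillating part of \eqref{Vn} determines $\xi\cdot W_{n+1}^*$.
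\end{enumerate}
By equivariance, \eqref{Mn} has no other components on $\cT_{1/\delta}$. All terms are even in time. The $\eta_n$ are $C^2$ in time, and the $\pi_n$ are continuous in time.

Each oscillating source term contains at least one oscillating factor, and $\sigma\le B^C$. Induction, with Step 1 and Lemma \ref{linear}, shows that $\eta_n^*$ and $\pi_n^*$ are supported in $\cT_{1/\delta}$. It also gives
\begin{equation}\label{corr}
\|\bar\eta_n\|_m\le B^{C_{n,m}},\qquad
\sum_{i\le2}\|\partial_t^i\eta_n^*(t)\|_{C^m_{y,\vartheta}}+\|\pi_n^*(t)\|_{C^m_{y,\vartheta}}\le B^{C_{n,m}}\sigma(t).
\end{equation}
These bounds use only a finite number of derivatives of $Z$, and that number depends only on $n$ and $m$.

\medskip\noindent
\textbf{Step 3. The exact flow.} Truncate $\eta$ at order $n$, truncate $\pi$ after $\pi_{n+1}^*$, and put $X^a=X+\eta|_{\vartheta=K\varphi}$. The errors in \eqref{M} and \eqref{V} are $O(K^{-n})$ as profiles, and each spatial derivative costs at most a factor $B^CK$. Hence
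\[
\|\cE(X^a)\|_{\cY^{k+1}}\le B^{C_{n,k}}K^{k+1-n},\qquad \|X^a-\id\|_{k+3}\le B^{C_{n,k}}K^{k+2}.
\]
We fix $n$ large in terms of $k$. We then take $N_k$ larger than the number of derivatives used, and so large that each factor $B^{C_{n,k}}$ in this proof is at most $K^{1/4}$.

Put $a=A\chi f'(K\varphi)$. By \eqref{corr},
\[
\nabla X^a=F+a\zeta w\otimes\xi+O(K^{-1/2})\qquad\text{in }C^2_tL^\infty .
\]
By Lemma \ref{ray}(2) and Step 1, the matrix \eqref{defH} of $X^a$ is at most
\[
\kappa'+\max\{a\,h(t),0\}+B^C\delta+B^CK^{-1/2}.
\]
Since $-\delta\le\chi f'\le1$, we have $ah\le\max\{Ah,0\}+B^C\delta$. For large $n_0$ and $N_k$, the matrix is thus at most $\kappa''-\frac1{2B}$.

Finally, convolve $X^a-\id$ with a radial mollifier at scale $K^{-n'}$, where $n'$ is large in terms of $k$. In $\cX^{k+2}$ this changes $X^a$ by at most $K^{k+3-n'}$. It makes every $\cX^m$ norm at most $K^{C_{k,m}}$. Apply Proposition \ref{newton} with $m=k$ and with $K^{k+3}$ in place of $B$. For large $n$ and $n'$ we obtain an exact flow $X_+$ that satisfies (c) and $\|X_+-X^a\|_k\le K^{-1}$. Properties (a) and (b) follow from \eqref{corr} and the bounds above. The choices of $\chi$, $f$, $K$ and the mollifier do not involve $A$, so $X_+$ is continuous in $A$.
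\end{proof}

\section{The double return}\label{return}

Let $q$ be a large constant, fixed in Lemma \ref{window}. We keep the notation \eqref{dist} and put $\alpha=\dot w^r(T)$.

\begin{defn}
An admissible flow on $[0,T]$ is \emph{$P$-ready} if $T\ge1/P$ and the following hold.
\begin{enumerate}
\item[(R1)] $|F|,|\dot F|,|\ddot F|\le P$ on $[0,T]\times\R^d$.
\item[(R2)] $|\alpha|\ge1/P$, $|g\cdot e|\ge1/P$ and $\alpha\,(g\cdot e)<0$.
\item[(R3)] $\dot\sigma(T)=-P^{-q}$.
\item[(R4)] $\sgn(g\cdot e)\,h\le\exp(-P^{1/25})$ on $[0,T]$.
\end{enumerate}
\end{defn}

Since $w^r(T)=0$, the flux $|w|^2\dot\sigma$ has zero derivative at $T$. Condition (R3) says that the flux itself almost vanishes there. This is the double return.

We treat the first step and the inductive step together. In each case $Q$ is the polynomial with $Q(0)=Q'(0)=0$ and the stated second derivative.

\medskip
\noindent\textbf{Case 0.} $X=X_0$ on $[0,T]$, with $T=1/P$ and $Q''(z)=(1-z^2)/2$.

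\noindent\textbf{Case 1.} $X$ is $P$-ready, and $Q''(z)=1-z$.
\medskip

In both cases $Q\simeq z^2$ on $[0,1]$. The function $QQ''$ vanishes at $0$ and $1$. It is positive in between, with a single critical point, at which it takes its maximum $\lambda_*$. Below, $P$ is large, and $o(1)$ denotes a quantity that tends to zero uniformly as $P\to\infty$.

\subsection{The last time window}

\begin{lem}\label{window}
If $q$ is large enough, then in both cases there is $t_0=T-\tau\in[0,T)$ with $\dot\sigma(t_0)=0$ and $\tau\le1/P$. Put $\Lambda=1/(|\alpha|\tau)$ and $z=(t-t_0)/\tau$. On $0\le z\le1$,
\begin{gather}
|v-e^r|+|w-e^s|+|v_z|+|w_z|=o(1),\qquad w^r=-\alpha\tau\,(Q''+o(1))\ \text{ in }C^1_z,\label{w1}\\
\sigma=1+o(1),\qquad \sigma_{zz}=\frac{\alpha\tau^3(g\cdot e)}{R(T)^3}\,(Q''+o(1)).\label{w2}
\end{gather}
Moreover $P\le\Lambda\le P^q$ and $\Lambda^{-1/2}\lesssim|\alpha|\le\Lambda^{1/4}$. The quantities $|e|$, $|\ell|$, $|g\cdot e|^{\pm1}$ and $\|\sigma w\otimes\xi\|_{C^2[0,T]}$ are at most $\Lambda^{1/4}$.
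\end{lem}

\begin{proof}
In Case 0 take $t_0=0$. Then $e=e^s+o(1)$, $\dot w(0)=0$, and $\ddot w^r=\partial_sb^r(y_*)+o(1)$. By Lemma \ref{Gamma}, the last limit and $g\cdot e^s$ are nonzero. Together with $w^r(T)=0$, this gives \eqref{w1}, $|\alpha|\simeq T$ and $\Lambda\simeq P^2$. The other listed quantities are bounded, and $\sigma=1+o(1)$.

In Case 1, the first two time derivatives of $v$ and $w$ are $O(P^2)$. Put $\beta=-\alpha(g\cdot e)/R(T)^3$. By (R1) and (R2), $cP^{-2}\le\beta\le CP^3$. By Taylor's formula and Lemma \ref{growth}, there is $n$ independent of $q$ such that, on $[T-P^{-n},T]$,
\[
\sigma=1+o(1),\qquad \dot w^r=\alpha(1+o(1)),\qquad \gamma=\beta(t-T)(1+o(1)).
\]
Integrating \eqref{amp} backward and using (R3), we find
\[
|w|^2\dot\sigma=-P^{-q}+\tfrac12\beta(T-t)^2(1+o(1)).
\]
For large $q$ this vanishes at a time $T-\tau$ in that interval, with $\tau^2=(2+o(1))P^{-q}/\beta$. This gives \eqref{w1} and $cP^{q/2-3}\le\Lambda\le CP^{(q+5)/2}$. The listed quantities, and $|\alpha|^{\pm1}$, are bounded by powers of $P$ that do not depend on $q$. We fix $q$ so large that these powers are at most $\Lambda^{1/4}$.

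In both cases, $\gamma=\alpha\tau(g\cdot e)R(T)^{-3}(Q''+o(1))$ on the window. Since $\dot\sigma(t_0)=0$ and $w_z=o(1)$, equation \eqref{amp} gives \eqref{w2}.
\end{proof}

For $\lambda$ in a fixed compact subinterval of $(0,\lambda_*)$, we use the amplitude
\begin{equation}\label{defA}
A(\lambda)=\frac{R(T)^3}{\lambda\,\alpha^2\tau^4\,(g\cdot e)} .
\end{equation}
Lemma \ref{window} gives $\Lambda^2\le|A|\le\Lambda^5$ and $A(g\cdot e)\gtrsim\Lambda^3$. Moreover,
\begin{equation}\label{sign}
A\,h\le1/P\qquad\text{on }[0,T].
\end{equation}
In Case 1 this follows from (R4). In Case 0 it holds because $h=-(g\cdot e)/8+o(1)$.

\subsection{Reproduction of the double return}

\begin{prop}\label{reproduce}
In each of the two cases there are constants $0<\lambda_1<\lambda_2<\lambda_*$ such that the following holds for large $P$. Let $X_+$ be a continuous family of admissible flows on $[0,T]$ that satisfy Proposition \ref{wave}(a), with $A=A(\lambda)$, $\lambda\in[\lambda_1,\lambda_2]$ and $B\ge\Lambda^{20}$. Put $P_+=\Lambda^6$.

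Then for some $\lambda$ and some $T_+\in[t_0+c\tau,T)$, the restriction of $X_+$ to $[0,T_+]$ is $P_+$-ready. Its distinguished wave satisfies
\begin{equation}\label{small}
\sigma_+\le\exp(-P_+^{1/25})\qquad\text{on }[0,t_0].
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. The next wave.} Put $L=\Lambda/\lambda$, $\tilde e=\ell-A\sigma(t_0)e$ and $\tilde w=F_+\tilde e$, all at $y_*$. By Proposition \ref{wave}(a),
\[
\tilde w=v+A(\sigma-\sigma(t_0))\,w+O(\Lambda^{-10})\qquad\text{in }C^2_t .
\]
By \eqref{w2} and \eqref{defA}, $A(\sigma-\sigma(t_0))=\sgn(\alpha)L\tilde Q$, where $\tilde Q(0)=\tilde Q_z(0)=0$ and $\tilde Q_{zz}=Q''+o(1)$. Since $L|\alpha|\tau=1/\lambda$, \eqref{w1} gives
\begin{equation}\label{wr}
\lambda\tilde w^r=\lambda-QQ''+o(1)\qquad\text{in }C^1[0,1].
\end{equation}
Put $\omega=|\tilde w|/L$. For $L^{-1/4}\le z\le1$ we have $LQ\ge cL^{1/2}$, and hence
\begin{equation}\label{omega}
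\omega=Q\,(1+o(1)),\qquad |\tilde w_z|\le CLz,\qquad \tilde w/|\tilde w|=\sgn(\alpha)e^s+o(1).
\end{equation}
Also
\begin{equation}\label{ge}
g\cdot\tilde e=-A(g\cdot e)(1+o(1))=-R(T)^3\lambda L^2\tau^{-2}(1+o(1)).
\end{equation}

Let $\tilde\sigma>0$ be an even solution of \eqref{amp} for the flow $X_+$ and the vector $\tilde e$. By \eqref{wr} and \eqref{ge}, the function $\Phi=\omega^2\tilde\sigma_z/\tilde\sigma$ solves
\begin{equation}\label{riccati}
\Phi_z=\lambda-QQ''+o(1)-\Phi^2/\omega^2 .
\end{equation}

For $\lambda<\lambda_*$, let $z_\lambda$ be the larger zero of $\lambda-QQ''$ in $(0,1)$. It is simple. By \eqref{wr}, $\tilde w^r$ has a unique zero $z_+=z_\lambda+o(1)$ near it. This zero is continuous in $\lambda$, and $\tilde w^r_z(z_+)\simeq1$. Put $T_+=t_0+\tau z_+$. Then $\tilde w(T_+)$ is parallel to $e^s$. So the distinguished wave of $X_+$ on $[0,T_+]$ is
\[
e_+=\pm\tilde e/|\tilde w(T_+)|,\qquad \sigma_+=\tilde\sigma/\tilde\sigma(T_+).
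\]

\medskip\noindent
\textbf{Step 2. Bounds for $\Phi$.} We first show that
\begin{equation}\label{Phi}
-Cz^3\le\Phi(z)\le\lambda z+Cz^3\qquad\text{for }2L^{-1/4}\le z\le1,
\end{equation}
with $C$ independent of $\lambda$. Lemma \ref{ray}(1) and \eqref{omega} give $\tilde\sigma_z/\tilde\sigma\ge-2-C/z$, which is the lower bound. On $[z/2,z]$ we have $\Phi_z\le2\lambda-\Phi^2/(C_1z^4)$ for a constant $C_1$. The function
\[
z'\mapsto2\lambda(z'-z/2)+\frac{C_1z^4}{z'-z/2}
\]
is a supersolution that is infinite at $z'=z/2$. This gives the upper bound.

Next, fix a small $z_1$ and integrate \eqref{riccati} from $z_1$. We obtain
\[
\Phi(z_+)\le\lambda+Cz_1^3-\int_{z_1}^{z_\lambda}QQ''\,dz+o(1).
\]
Since $z_\lambda\to1$ as $\lambda\to0$, we can fix $z_1$ and then $\lambda_1>0$ so that
\begin{equation}\label{neg}
\Phi(z_+)\le-c\qquad\text{when }\lambda=\lambda_1 .
\end{equation}

Now let $\lambda\ge\lambda_1$. We claim that there is a constant $\epsilon_0>0$ such that
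\begin{equation}\label{pos}
\Phi\ge c\epsilon^2\quad\text{on }[2\epsilon,3\epsilon],\qquad\text{whenever }2L^{-1/4}\le\epsilon\le\epsilon_0 .
\end{equation}
Indeed, on $[\epsilon,3\epsilon]$ we have $\Phi_z\ge\lambda_1/2-C\Phi^2/\epsilon^4$. This is at least $\lambda_1/4$ as long as $|\Phi|\le c\epsilon^2$. Since $\Phi(\epsilon)\ge-C\epsilon^3$, the function $\Phi$ reaches the level $c\epsilon^2$ before $z=2\epsilon$, and it cannot then fall below that level on $[2\epsilon,3\epsilon]$.

Apply \eqref{pos} with $\epsilon=\epsilon_0$. On $[3\epsilon_0,1]$ we have $\Phi_z\ge-(\lambda_*-\lambda)-o(1)-C\Phi^2$. The solution of $\Phi_z=-C\Phi^2$ with initial value $c\epsilon_0^2$ stays above a positive constant on this interval. Hence we can fix $\lambda_2<\lambda_*$, close to $\lambda_*$, so that
\begin{equation}\label{pos2}
\Phi(z_+)>0\qquad\text{when }\lambda=\lambda_2 .
\end{equation}

\medskip\noindent
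\textbf{Step 3. Verification of readiness.} The number $\dot\sigma_+(T_+)=\Phi(z_+)/(\tau\omega(z_+)^2)$ is continuous in $\lambda$. By \eqref{neg} and \eqref{pos2}, it equals $-P_+^{-q}$ for some $\lambda\in[\lambda_1,\lambda_2]$. We fix this $\lambda$, which gives (R3).

Condition (R1) follows from Proposition \ref{wave}(a), Lemma \ref{window} and $|A|\le\Lambda^5$. The bound $T_+\ge1/P_+$ follows from $T_+\ge cT\ge c/P$.

Since $|\tilde w(T_+)|\simeq\Lambda$, we have $|\alpha_+|\simeq1/(\tau\Lambda)\ge1/\Lambda$. By \eqref{ge}, $|g\cdot e_+|\ge1$. The product $\alpha_+(g\cdot e_+)$ has the sign of $\tilde w^r_z(z_+)\,(g\cdot\tilde e)$, which is negative. This proves (R2).

Now take $\epsilon=2L^{-1/4}$ in \eqref{pos}. On $[2\epsilon,3\epsilon]$ we get $\tilde\sigma_z/\tilde\sigma\ge c\epsilon^{-2}$. So $\tilde\sigma$ grows by a factor at least $\exp(c\Lambda^{1/4})$ across this interval. By Lemma \ref{growth},
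\[
\sigma_++|h_+|\le P_+^C\exp(-c\Lambda^{1/4})\le\exp(-P_+^{1/25})\qquad\text{on }[0,t_0+2\epsilon\tau],
\]
because $\Lambda^{1/4}=P_+^{1/24}$. This proves \eqref{small}, and it proves (R4) on this interval.

It remains to consider $2\epsilon\le z\le z_+$. There $\nu_+$ is orthogonal to $\tilde w$, and $\nu_+(T_+)=e^r$. So \eqref{omega} and continuity give $\nu_+^r=|\nu_+|(1+o(1))$. By \eqref{Phi}, $|\tilde\sigma_z/\tilde\sigma|\le Cz^{-3}$. Using \eqref{omega} and \eqref{ge}, we bound the ratio of the first term in \eqref{defh} to the second by
\[
C\,\frac{z^{-3}\cdot Lz\cdot\tau^{-2}}{L^2\tau^{-2}}=\frac{C}{Lz^2}\le CL^{-1/2}.
\]
Hence $h_+$ has the sign of $-g\cdot e_+$ there. This completes (R4).
\end{proof}

\section{Proofs of the main results}\label{final}

\subsection{The iteration}

Take $P_0$ large, put $T_0=1/P_0$, and start with $X_0$ on $[0,T_0]$. Given $X_j$ on $[0,T_j]$ and $P_j$, put
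\[
K_j=\exp(P_j^{1/30}),\qquad B_j=K_j^{1/N_{k_j}},
\]
where the integers $k_j$ are chosen below. Apply Proposition \ref{wave} with the amplitudes \eqref{defA}, and then Proposition \ref{reproduce}. This produces a flow $X_{j+1}$ on $[0,T_j]$ whose restriction to $[0,T_{j+1}]$ is $P_{j+1}$-ready. By Lemma \ref{window},
\begin{equation}\label{Pj}
P_j^6\le P_{j+1}\le P_j^{6q}.
\end{equation}

We now choose $k_j$ and check the hypotheses. Let $j\ge1$ and $k\ge k_{j-1}$. By Proposition \ref{wave}(c), $\|Z_j\|_{N_k}\le K_{j-1}^{C_k}$, where $C_k$ is the largest of the finitely many relevant constants. By \eqref{Pj},
\[
\log K_j/\log K_{j-1}\ge P_{j-1}^{1/6}.
\]
So there is an increasing unbounded function $\mathsf P(k)$ such that, if $P_{j-1}\ge\mathsf P(k)$, the choice $k_j=k$ gives
\begin{equation}\label{choice}
B_j\ge\max\big\{\|Z_j\|_{N_k},\ N_k,\ K_{j-1},\ \exp(P_j^{1/60})\big\},\qquad K_j^{k+1}\le\exp(P_j^{1/25}).
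\end{equation}
Take $P_0\ge\mathsf P(d)$ and $k_0=d$. For $j\ge1$, let $k_j$ be the largest $k$ with $\mathsf P(k)\le P_{j-1}$. Then $k_j$ is nondecreasing and tends to infinity.

At $j=0$ the norms of $Z_0$ are fixed. For large $P_0$, the first bound in \eqref{choice} therefore holds there as well, without the entry $K_{j-1}$. In every step $B_j\ge\Lambda_j^{20}\ge|A|$.

By \eqref{sign}, step $j$ increases the upper bound for $H$ by at most $2/P_j$. It increases $\sup(|Z|+|\dot Z|)$ by at most $1/B_j$. For large $P_0$, all the flows are thus admissible and satisfy $|Z_j|+|\dot Z_j|\le\frac18$. The iteration continues indefinitely.

Let $t_{0,j}$ be the time given by Lemma \ref{window} at step $j$. Then
\[
T_j-1/P_j\le t_{0,j}<T_{j+1}<T_j,\qquad T_1\ge c/P_0 .
\]
By \eqref{Pj}, the sequences $T_j$ and $t_{0,j}$ have a common limit $T_*>0$.

\subsection{Blow-up}

\begin{proof}[Proof of Theorem \ref{main}]
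For $j\ge1$, Proposition \ref{wave}(b), \eqref{small} and \eqref{choice} give
\[
\|X_{j+1}-X_j\|_{C^2([0,t_{0,j-1}];H^{k_j})}\le C/B_j .
\]
Hence $X_j$ converges in $C^2([0,T];H^m)$ for every $T<T_*$ and every $m$. The limit $X$ is a flow on each such interval. Formula \eqref{eulerian} defines a smooth solution $u$ of \eqref{euler} on $[0,T_*)$, with
\[
u_0=r^{-1}(\Gamma\circ X(0)^{-1})\,e^\theta\in C_c^\infty(\R^d).
\]
The solutions $u_j$ associated with $X_j$ satisfy $u_j(0)\to u_0$ in every $H^m$.

Suppose that $u$ extends smoothly beyond $T_*$. By continuous dependence, $\nabla u_{j+1}$ is bounded on $[0,T_j]\times\R^d$, uniformly in large $j$. The same holds for $\nabla\bar u_{j+1}$, because $\bar u_{j+1}$ is the average of $u_{j+1}$ and its mirror image in the $x'$-plane. The matrices $F_{j+1}(0)$ are uniformly bounded. By Gr\"onwall's inequality, so are the matrices $F_{j+1}(T_j,y_*)$.

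On the other hand, let $\ell$ and $A$ be the vector and the amplitude used at step $j$. Proposition \ref{wave}(a) gives
\[
F_{j+1}(T_j,y_*)\,\ell=e^r+Ae^s+o(1),\qquad |A|\ge\Lambda_j^2,\qquad |\ell|\le\Lambda_j^{1/4}.
\]
Since $\Lambda_j\to\infty$, this is a contradiction. Thus the lifespan of $u$ is $T_*$.
\end{proof}

\subsection{Structure of the singularity}

\begin{proof}[Proof of Theorem \ref{structure}]
The velocity is bounded, by \eqref{eulerian} and $|Z|+|\dot Z|\le\frac18$. By Proposition \ref{wave}(a), $X_j\to X$ uniformly, so $X$ extends continuously to $t=T_*$. Let $\mathcal S$ be the image under $X(T_*)$ of the orbit of $y_*$. It is an orbit on which $r,s>1$.

The sets $\cT_{B_j}$ decrease to the orbit of $y_*$. By Proposition \ref{wave}(b), all spatial derivatives of $Z$ and $\dot Z$ are bounded on $[0,T_*)$ outside each $\cT_{B_j}$. Given a neighborhood of $\mathcal S$, it contains $X(t,\cT_{B_j})$ for some $j$ and all $t$ close to $T_*$. Since $\det F=1$, formula \eqref{eulerian} shows that every spatial derivative of $u$ is bounded outside that neighborhood. But $\nabla u$ is unbounded, by Theorem \ref{main}. By symmetry it is unbounded near every point of $\mathcal S$. This proves (1).

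Outside $\cT_{B_j}$, condition (R1) and Proposition \ref{wave}(a) give $|F|+|\dot F|\le CP_j$. Therefore
\[
|\nabla u|\circ X\le C(1+|\dot F|)\,|F^{-1}|\le CP_j^d\qquad\text{outside }\cT_{B_j}.
\]
Outside $\cT_{B_0}$, the function $|\nabla u|\circ X$ is bounded in $L^2\cap L^\infty$. The map $X(t)$ preserves volume, and $|\cT_{B_j}|\le C/B_j$. Using \eqref{Pj} and \eqref{choice}, we obtain
\[
\|\nabla u(t)\|_{L^p}\le C+C\sum_{j\ge0}P_j^{6qd}\exp\big(-P_j^{1/60}/p\big).
\]
With $n=60(6qd+1)$, the $j$-th term is at most $n!\,p^n/P_j$. Summing over $j$ proves (2).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BCH} J. Bang, A. Cheskidov, H. Hou, \emph{Interior blow-up of smooth axisymmetric Euler flows in a cylinder}, arXiv:2612.15260.
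\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984), 61--66.
\bibitem{Br} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989), 225--255.
\bibitem{CH} J. Chen, T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis}, arXiv:2210.07191.
\bibitem{CJL} K. Choi, I.-J. Jeong, D. Lim, \emph{On global regularity of some bi-rotational Euler flows in $\R^4$}, arXiv:2402.18111.
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.
\bibitem{CC} A. D. D. Craik, W. O. Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London A 406 (1986), 13--26.
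\bibitem{DE} T. D. Drivas, T. M. Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, EMS Surv. Math. Sci. 10 (2023), 1--100.
\bibitem{EL} K. Egamberganov, D. Lim, \emph{On the upper bound for the vorticity growth of bi-rotational Euler flows without swirl}, arXiv:2607.27560.
\bibitem{El} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021), 647--727.
\bibitem{EP} T. M. Elgindi, F. Pasqualotto, \emph{From instability to singularity formation in incompressible fluids}, arXiv:2310.19780.
\bibitem{JL} I.-J. Jeong, D. Lim, \emph{Support growth of vorticity for bi-rotational Euler flows in high dimensions}, arXiv:2510.18335.
\bibitem{Kato} T. Kato, \emph{Quasi-linear equations of evolution, with applications to partial differential equations}, Lecture Notes in Math. 448, Springer, 1975, 25--70.
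\bibitem{KP} T. Kato, G. Ponce, \emph{Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. 41 (1988), 891--907.
\bibitem{KY} B. Khesin, C. Yang, \emph{Higher-dimensional Euler fluids and Hasimoto transform: counterexamples and generalizations}, arXiv:1902.08834.
\bibitem{OAI} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, September 2026.
\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang, Z. Zhang, \emph{Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity}, arXiv:2605.19716.
\bibitem{Zh} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
\bibitem{AX} \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.
\bibitem{HD} \emph{Finite-time blow-up of $C^1$ solutions to the incompressible Euler equations in higher dimensions}, arXiv:2612.23592.
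\end{thebibliography}
\end{document}
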